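# The quantitative isoperimetric inequality with optimal dependence on dimension and volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the best constant in the quantitative isoperimetric inequality $\mathcal A(E)^2\le C_n\,\delta(E)$ in $\mathbb R^n$ grows exactly linearly in $n$. The previous upper bound was of order $n^{17}$. The result is a case of one inequality valid in $\mathbb R^n$, $\mathbb S^n$ and $\mathbb H^n$, which determines the stability constant up to an absolute factor in every dimension and at every volume. We deduce the optimal dimensional dependence in the Fusco–Julin inequality, in Fuglede's barycentric inequality and in the quantitative Faber–Krahn inequality. We also obtain the optimal dependence on the mass for the Fraenkel asymmetry in Gauss space.

## 1. Introduction

Let $E\subset\mathbb R^n$, $n\ge2$, have finite positive volume and finite perimeter $P(E)$. Let $B$ be the ball of the same volume centered at the origin, and let $\bar x$ be the barycenter of $E$ when it exists. The isoperimetric deficit, the Fraenkel asymmetry and the barycentric asymmetry are
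$$\delta(E)=\frac{P(E)}{P(B)}-1,\qquad \mathcal A(E)=\min_y\frac{|E\Delta(B+y)|}{|E|},\qquad \mathcal A_0(E)=\frac{|E\Delta(B+\bar x)|}{|E|}.$$
Fusco, Maggi and Pratelli [FuMP] proved that
$$\mathcal A(E)^2\le C_n\,\delta(E).\tag{1}$$
We study the best constant $C_n$.

### Known results

The value of $C_n$ is unknown even in the plane. There it is conjectured that $1/C_2\approx0.3931$ [CL, BCH1], and the convex case is solved [AFN]. Estimating $C_2$ was one motivation of Bianchini, Croce and Henrot [BCH2] for studying $\mathcal A_0$.

For general $n$, the best bound I know is due to Figalli, Maggi and Pratelli [FiMP]:
$$\sqrt{C_n}\le 181\,n^7(2-2^{1-1/n})^{-3/2},\qquad\text{so that}\qquad C_n=O(n^{17}).$$
For convex bodies the exponent was lowered to $7$ by Segal [Se] and to $5.5$ by Kolesnikov and Milman [KM]. These three works also cover anisotropic perimeters. In the other direction, two distant equal balls give $C_n\ge n$.

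For the $L^p$ Sobolev inequality, the optimal order in $n$ of the stability constant was found by Dolbeault, Esteban, Figalli, Frank and Loss [DEFFL] for $p=2$, and by Zhou and Zou [ZZ] for each fixed $p>1$. These results do not cover the isoperimetric endpoint $p=1$.

Analogues of (1) hold on the sphere [BDF] and in hyperbolic space [BDS], with non-explicit constants depending on dimension and volume. In Gauss space, Barchiesi, Brancolini and Julin [BBJ] obtained a dimension-free constant.

### New results

Let $M$ be $\mathbb R^n$, $\mathbb S^n$ or $\mathbb H^n$, with $n\ge2$. Let $I(v)$ be the perimeter of a geodesic ball of volume $v$. The isoperimetric inequality says that $P(E)\ge I(|E|)$. Put
$$\alpha(E)=\inf\{|E\Delta B|:\ B\text{ a geodesic ball},\ |B|=|E|\}.$$

**Theorem A.** *There is an absolute constant $c_0>0$ such that, for every such $M$ and every set $E\subset M$ of finite perimeter and volume $v\in(0,|M|)$,*
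$$P(E)-I(v)\ \ge\ c_0\,|I''(v)|\,\alpha(E)^2.\tag{2}$$
*For every $M$ and every $v$, the inequality fails if $c_0$ is replaced by $2$.*

In $\mathbb R^n$ we have $v^2|I''(v)|=\frac{n-1}{n^2}I(v)$. Hence
$$n\le C_n\le 2n/c_0 .$$
This is part (i) of the next theorem.

**Theorem B.** *There is an absolute constant $C$ such that the following hold in $\mathbb R^n$ for all $n\ge 2$.*

(i) $\mathcal A(E)^2\le Cn\,\delta(E)$.

(ii) $\displaystyle\inf_y\int_{\partial^*E}\Big|\nu_E-\frac{x-y}{|x-y|}\Big|^2d\mathcal H^{n-1}\le Cn\,\big(P(E)-P(B)\big)$.

(iii) *If $E$ is convex, then $\mathcal A_0(E)^2\le Cn\,\delta(E)$. For any $E$ with finite second moments, $\mathcal A_0(E)^2\le Cn\,\kappa\,\delta(E)$, where $\kappa=\|\mathrm{Cov}\,E\|_{op}/\|\mathrm{Cov}\,B\|_{op}$ and $\mathrm{Cov}$ is the covariance matrix of the uniform probability measure.*

(iv) *If $\Omega$ is open with finite positive volume, $|B|=|\Omega|$, and $\lambda_1$ is the first Dirichlet eigenvalue, then*
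$$\mathcal A(\Omega)^2\le Cn\Big(\frac{\lambda_1(\Omega)}{\lambda_1(B)}-1\Big).$$

*In none of these can $n$ be replaced by $o(n)$.*

With constants depending on $n$, (ii) is due to Fusco and Julin [FJ], and the convex case of (iii) to Fuglede [Fu2]. The latter was extended to connected planar sets in [BCH2] and to bounded sets in [GP]. Inequality (iv) is due to Brasco, De Philippis and Velichkov [BDV], and a computable constant was obtained by Guerra, Machado and Ramos [GMR]. The optimal order in $n$ is what is new.

Now let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$ and $P_\gamma$ the perimeter weighted by its density. If $\gamma(E)=\gamma\{x_1<s\}$, put
$$\varphi(s)=(2\pi)^{-1/2}e^{-s^2/2},\qquad \alpha_\gamma(E)=\min_{|e|=1}\gamma(E\Delta\{x\cdot e<s\}).$$

**Theorem C.** $\ \alpha_\gamma(E)^2\le 9c_0^{-1}\,\varphi(s)\,\big(P_\gamma(E)-\varphi(s)\big)$.

The bound for $\alpha_\gamma$ in [BBJ] has an additional factor $1+s^2$, which is necessary for the stronger asymmetry studied there. The factor $\varphi(s)$ in Theorem C is optimal for every $s$.

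The value of $c_0$ given by the proof is computable but extremely small. The results determine orders of magnitude and do not settle the conjecture on $C_2$.

### Method and credits

The main step is to prove (2) in an $L^1$ neighborhood of the ball whose relative size is an absolute constant. We use enclosed volume as the radial variable and divide space into a thin shell and two tails. In the shell, a duality argument extends Fuglede's spectral estimate [Fu1] to arbitrary sets. For the tails, we apply the isoperimetric inequality to a radially stretched set. Stretching gains a factor $L$ at a cost of order $L^{2/3}$, uniformly in $M$ and $v$.

The division into three ranges is modelled on [DEFFL]. So is the passage from local to global by a continuous deformation, which goes back to Christ [Ch]. Dual vector fields and paths of polarizations are also used in [ZZ]. The excess comes from [FJ]. For (iv) we propagate asymmetry along level sets, an idea from [GMR]; see also [WL].

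Throughout, $c$ and $C$ denote positive absolute constants. Standard facts on $BV$ functions, including slicing, are in [AFP].

## 2. Coordinates and excess

Fix $o\in M$ and write $x=\exp_o(r\theta)$ with $\theta\in S^{n-1}$. The metric is $dr^2+\mathrm{sn}(r)^2d\theta^2$, where $\mathrm{sn}(r)$ is $r$, $\sin r$ or $\sinh r$. Replace $r$ by the volume $t\in(0,V)$ of the ball of radius $r$, where $V=|M|$, and call this ball $B_t$.

Then $dt=I(t)\,dr$, and the volume measure is $dt\,d\sigma$, with $\sigma$ the uniform probability measure on $S^{n-1}$. Moreover
$$I'=(n-1)\frac{\mathrm{sn}'}{\mathrm{sn}}=\operatorname{div}\partial_r,\qquad J:=-I''=\frac{n-1}{\mathrm{sn}^2\,I}=\mathrm{const}\cdot I^{-p},\qquad p=\frac{n+1}{n-1}\in(1,3].$$

Let $\Sigma$ be $S^{n-1}$ with the metric $(n-1)d\theta^2$. The first two eigenvalues of $-\Delta_\Sigma$ are $0$, for constants, and $1$, for linear functions. All others exceed $2$. The metric of $M$ is $I^{-2}dt^2+(IJ)^{-1}g_\Sigma$.

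For a set $F$ of finite volume and perimeter, let $(\xi,\zeta)=-(D_t\chi_F,D_\Sigma\chi_F)$. These are measures on $(0,V)\times\Sigma$, with derivatives taken relative to $dt\,d\sigma$. With the usual meaning of a one-homogeneous function of a measure,
$$P(F)=\int\sqrt{I^2\xi^2+IJ|\zeta|^2}.\tag{3}$$
For $A\subset(0,V)$ define the *excess*
$$\mathcal X(F;A)=\int_{A\times\Sigma}e_{I,J}(\xi,\zeta),\qquad e_{I,J}(\xi,\zeta)=\sqrt{I^2\xi^2+IJ|\zeta|^2}-I\xi .$$
It is the integral of $1-\nu_F\cdot\partial_r$ over $\partial^*F\cap\{t\in A\}$. Write $\mathcal X(F)$ when $A=(0,V)$. The divergence theorem gives
$$P(F)=\mathcal X(F)+\int_FI'(t).\tag{4}$$
Writing the square root as the support function of an ellipsoid gives
$$e_{I,J}(\xi,\zeta)=\max\{-y\xi+z\cdot\zeta:\ y^2/I+|z|^2/J\le2y\}.\tag{5}$$

We shall use three properties of the excess.

* $e_{I,J}$ is nondecreasing in $I$ and in $J$, and $e_{kI,kJ}=k\,e_{I,J}$.
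* $e_{I,J}\ge 2I\xi_-$, where $\xi_-$ is the negative part of $\xi$.
* $e_{I,J}=0$ if $\zeta=0$ and $\xi\ge0$. In particular, $F\cup B_t$ and $F\cap B_t$ have no excess on $\partial B_t$.

**Normalization.** Passing to the complement on the sphere, we assume $v\le V/2$. We divide all volumes by $v$ and all perimeters by $v^2J(v)$. This preserves (2)–(5), and now
$$v=1,\qquad V\ge2,\qquad J(1)=1.$$
Set $B=B_1$, $I_1=I(1)$ and $H=I'(1)$, so that $J=(I_1/I)^p$. Fix
$$\eta=\tfrac1{300},\qquad a=1-\eta,\qquad b=1+\eta .$$

**Lemma 1.**

(a) $0\le H\le I_1-\frac12$.

(b) *On $(0,1]$ we have $1\le I_1/I\le J\le t^{-3}$. On $[1,\frac32]$ we have $J\le8$.*

(c) *If $|t-1|\le2\eta$, then $|I/I_1-1|\le|t-1|$ and $|J^{\pm1}-1|\le4|t-1|$.*

(d) *For $L\ge1$, the number $\rho\in(0,1)$ defined by $I'(\rho)=H+L$ satisfies $\rho\ge\frac13e^{-6L^2}$.*

*Proof.* The function $I$ is concave, nonnegative on $[0,2]$ and nondecreasing on $[0,1]$, with $I(0)=0$. Hence $|I/I_1-1|\le|t-1|$ on $[0,2]$. Since $1<p\le3$, this gives (b) and (c). Also $I_1-H=\int_0^1tJ\,dt\ge\frac12$, which gives (a).

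In (d), $\rho$ exists because $I'(0+)=\infty$, and $\int_\rho^1J=L$. Put $x=I/I_1$. By (a) and (b),
$$\log\frac1{x(\rho)}=\int_\rho^1\frac{I'}I\le\frac{H+L}{I_1}\int_\rho^1J\le3L^2 .$$
For $t\le1$,
$$I'(t)^2-H^2=2\int_t^1JI'=2I_1\int_{x(t)}^1y^{-p}\,dy\le I_1(x^{-2}-1).$$
By (a), $x'^2\le2x^{-2}$, so $x(t)^2\le3t$. Take $t=\rho$. ∎

## 3. The stretching lemma

Put $t_0=1+\eta/3$ and $t_1=1+2\eta/3$. For $L\ge1$ let
$$K=128\,\eta^{-2}L^{2/3},\qquad \varepsilon_1=\frac{e^{-18L^2}}{108K}.$$

**Lemma 2.** *Let $G\subset\{t>t_0\}$ have finite perimeter and $|G|\le\varepsilon_1$. Then $F=B_{t_0}\cup G$ satisfies*
$$K\,\mathcal X(F;(t_0,t_1))+\mathcal X(F;[t_1,V))\ \ge\ \int_{G\cap\{t>t_1\}}\big(L+H-I'(t)\big)-|G|.\tag{6}$$

*Proof.* Take $\rho$ from Lemma 1(d). By Hölder's inequality and Lemma 1(b),
$$\int_\rho^1\sqrt J\le\Big(\int_\rho^1J\Big)^{1/3}\Big(\int_0^1J^{1/4}\Big)^{2/3}\le4^{2/3}L^{1/3}.$$
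Therefore $k:=\frac3\eta\int_\rho^{t_1}\sqrt J\le8L^{1/3}/\eta$, and $2k^2\le K$.

Define an increasing bi-Lipschitz map $\phi:[t_0,V)\to[\rho,V)$ by
$$\phi(t_0)=\rho,\qquad \sqrt{J(\phi)}\,\phi'=k\ \text{ on }[t_0,t_1],\qquad \phi(t)=t\ \text{ for }t\ge t_1 .$$
The choice of $k$ makes $\phi$ continuous at $t_1$. Let $\tilde G$ be the image of $G$ under $(t,\theta)\mapsto(\phi(t),\theta)$. Put $\tilde F=B_\rho\cup\tilde G$ and $\tilde m=|\tilde G|$. Since $J\ge\frac12$ on $[\rho,t_1]$, we have $\phi'\le\sqrt K$. Thus $\tilde m\le\sqrt K|G|\le\frac12$.

The change of variables sends $(\xi,\zeta)$ to $(\xi,\phi'\zeta)$. On $(t_0,t_1)$ we have $I(\phi)\le2I\le KI$ and $k^2\le KJ$. Hence
$$e_{I(\phi),J(\phi)}(\xi,\phi'\zeta)=e_{I(\phi),k^2}(\xi,\zeta)\le K\,e_{I,J}(\xi,\zeta).$$
The excess on $[t_1,V)$ is unchanged, and $\tilde F$ has none on $(0,\rho]$. So the left side of (6) is at least $\mathcal X(\tilde F)$.

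On $[\rho,\frac32]$ we have $J\le8\rho^{-3}$. By (4), the isoperimetric inequality and Taylor's formula,
$$\mathcal X(\tilde F)\ge I(\rho+\tilde m)-I(\rho)-\int_{\tilde G}I'\ge\int_{\tilde G}(L+H-I')-4\rho^{-3}\tilde m^2 .$$
The last integrand is nonnegative for $t\ge\rho$, and $\tilde G$ agrees with $G$ in $\{t>t_1\}$. Finally, $4\rho^{-3}\tilde m^2\le4\rho^{-3}K\varepsilon_1|G|\le|G|$ by Lemma 1(d). ∎

Since $K$ is of order $L^{2/3}$, we can fix an absolute constant $L$ such that
$$L\ge9K/\eta .\tag{7}$$
Set $\varepsilon_0=(\varepsilon_1/6)^2$. From now on $K$, $\varepsilon_1$ and $\varepsilon_0$ are absolute constants.

## 4. The local estimate

Let $|E|=1$ and $D=P(E)-I_1$. Given a center $o$, define
$$W=\mathcal X(E;[a,b]),\qquad Q=\int_{(E\Delta B)\cap\{a<t<b\}}|t-1|,$$
$$m_+=|E\setminus B_b|,\qquad m_-=|B_a\setminus E|,\qquad m=m_++m_- .$$

**Proposition 3.** *If $\alpha(E)\le\varepsilon_0$, there is a center $o$ for which $|E\Delta B|\le\varepsilon_1$ and*
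$$W+Q+m+|E\Delta B|^2\le CD .$$

*Proof.* We may assume that $\alpha=\alpha(E)>0$.

**Step 1: the center.** Let $\Psi(t)=\int_1^t\mathbf 1_{(a,b)}\,I_1/I$. This is an affine function of $r$ in the shell $\{a<t<b\}$ and is constant on each side of it. It satisfies
$$\tfrac12\min(|t-1|,\eta)\le|\Psi(t)|\le2\eta .$$
Consider the following function of the center:
$$f(o)=\int_E\Psi(t)-\int_B\Psi(t)=\int_{E\Delta B}|\Psi(t)|.$$
We have $\inf f\le2\eta\alpha$. If $M$ is noncompact, then $\liminf_{o\to\infty}f\ge\eta/2$. So $f$ has a minimum point, which we take as $o$. For $0<s\le\eta$,
$$|E\Delta B|\le2s+2f(o)/s.$$
Taking $s=\eta\sqrt\alpha$ gives
$$m\le|E\Delta B|\le6\sqrt\alpha\le\varepsilon_1\le\eta/3 .$$

The term $\int_B\Psi$ does not depend on $o$, and the gradient of $o\mapsto d(o,x)$ is $-\theta$. Differentiating $f$ under the integral sign gives $\int_{E\cap\{a<t<b\}}\theta=0$. Therefore the function
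$$g(\theta)=\int_a^b(\chi_E-\chi_B)(t,\theta)\,dt$$
is orthogonal to the linear functions on $\Sigma$. Also $|g|\le\eta$ and $\int g\,d\sigma=m_--m_+$.

**Step 2: the shell.** Let $\Theta$ be the set of $\theta$ for which $t\mapsto\chi_E(t,\theta)$ has an upward jump in $[a,b]$. Since $I\ge\frac14$ there, slicing gives
$$\sigma(\Theta)\le\xi_-([a,b]\times\Sigma)\le2W.\tag{8}$$
A fiber with $\theta\notin\Theta$ contributes exactly $g(\theta)^2/2$ to $Q$, and any fiber contributes at most $\eta^2$. Thus
$$Q\le\tfrac12\|g\|_2^2+2\eta^2W.\tag{9}$$

Because $\Sigma$ has nonnegative Ricci curvature, its heat semigroup satisfies $\|\nabla e^{s\Delta}g\|_\infty\le(2s)^{-1/2}\|g\|_\infty$ [BGL, §4.7]. For $s>0$ consider the smooth function
$$w=2(1-\Delta)^{-1}e^{s\Delta}g=2\int_0^\infty e^{-\tau}e^{(s+\tau)\Delta}g\,d\tau .$$
Then $|\nabla w|\le\sqrt{2\pi}\,\eta\le3\eta$.

Put $z=-\nabla w$ and $y=\frac{1+5\eta}2|z|^2$. In the shell,
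$$y^2/I+|z|^2/J\le(36\eta^2+1+4\eta)|z|^2\le2y,$$
so $(y,z)$ is admissible in (5). Both $y$ and $z$ are independent of $t$, and the integral of $\xi$ along each fiber is at most $1$. Integrating by parts on $\Sigma$, we obtain
$$W\ge\int_{(a,b)\times\Sigma}(-y\xi+z\cdot\zeta)\ge\int_\Sigma g\,(-\Delta w)\,d\sigma-\frac{1+5\eta}2\int_\Sigma|\nabla w|^2d\sigma .$$

Expand $g$ in eigenfunctions and let $s\to0$. Constants contribute nothing, and the eigenvalue $1$ is absent by Step 1. An eigenvalue $\mu\ge2$ has coefficient
$$\frac{2\mu}{1+\mu}-(1+5\eta)\frac{2\mu}{(1+\mu)^2}\ge\frac89-\frac{5\eta}2\ge\frac78 .$$
So $W\ge\frac78(\|g\|_2^2-m^2)$. Together with (9), this gives
$$(1+4\eta)Q\le\tfrac35W+m^2 .\tag{10}$$
In particular $Q\le R$, where $R:=W+m^2$.

Since $|E|=|B|$ and $I'$ is decreasing, (4) gives
$$D=\mathcal X(E)-\int_{E\Delta B}|I'-H|.\tag{11}$$
The shell contributes at least $W-(1+4\eta)Q$ to the right side. By (4), the regions $\{t>b\}$ and $\{t<a\}$ contribute
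$$D_+=\mathcal X(E;(b,V))-\int_{E\setminus B_b}(H-I')=P(E\cup B_b)-I(b)-Hm_+,$$
$$D_-=\mathcal X(E;(0,a))-\int_{B_a\setminus E}(I'-H)=P(E\cap B_a)-I(a)+Hm_- .$$
Consequently
$$D\ge\tfrac25W-m^2+D_++D_- .\tag{12}$$
Apply the isoperimetric inequality to $E\cup B_b$ and to $E\cap B_a$. Since $|I'-H|\le4\eta$ on $[1-2\eta,1+2\eta]$, we get
$$D_\pm\ge-4\eta\,m_\pm .\tag{13}$$
The next two steps turn these small losses into gains.

**Step 3: the outer tail.** Apply Lemma 2 to $G=E\cap\{t>t_0\}$. We have $|G|\le m_++3Q/\eta\le m_++KR$. The left side of (6) is at most $KW+\mathcal X(E;(b,V))$. Hence
$$D_+\ge(L-1)m_+-2KR .$$
Take the convex combination of this inequality, with weight $1/(20K)$, and (13). By (7), $L-1\ge40K$, so
$$D_+\ge m_+-R/10 .\tag{14}$$

**Step 4: the inner tail.** Let $q=\sigma\{\theta:\chi_E(a-,\theta)=0\}$. We first show that
$$q\le3R .\tag{15}$$
Reflect the holes of $E$ in the shell outward, by setting
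$$G=\{(t,\theta):\ t_0<t<b,\ (2-t,\theta)\notin E\},\qquad F=B_{t_0}\cup G .$$
Then $|G|\le\varepsilon_1$ and $|G|\le3Q/\eta\le KR$.

Reflection combined with complementation preserves $\xi$ and changes the sign of $\zeta$. The values of $I$ and $J$ at $t$ and at $2-t$ agree within a factor $2$. The set $F$ has no excess on $\partial B_{t_0}$ or $\partial B_b$. So $\mathcal X(F)\le2W$, and Lemma 2 gives
$$\big|\{a<t<a+\eta/3\}\setminus E\big|=|G\cap\{t>t_1\}|\le3KR/L\le\eta R/3 .$$
If $\chi_E(a-,\theta)=0$ and $\theta\notin\Theta$, the whole fiber over $(a,b)$ misses $E$. By the last bound, such $\theta$ have measure at most $R$. With (8), this proves (15).

Next, $P(E\cap B_a)-I(a)=P(B_a\setminus E)-2I(a)q$. The isoperimetric inequality for $B_a\setminus E$, and then the concavity of $I$, give
$$D_-\ge I(m_-)-2I_1q\ge I_1(m_--2q).\tag{16}$$
Take the convex combination of (16), with weight $5\eta/I_1\le1$, and (13). Using (15),
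$$D_-\ge\eta m_--10\eta q\ge\eta m_--R/10 .\tag{17}$$

**Step 5: conclusion.** By (12), (14), (17) and $m\le\eta/3$,
$$D\ge\tfrac15W+\eta m-\tfrac65m^2\ge\tfrac15W+\tfrac\eta2m .$$
Hence also $Q\le R\le CD$.

Let $\ell(\theta)$ be the length of the fiber of $E\Delta B$ in the shell. Any subset of $\mathbb R$ of length $\ell$ has $\int|t-1|\,dt\ge\ell^2/4$. Therefore
$$\|\ell\|_2^2\le4Q,\tag{18}$$
and $|E\Delta B|^2\le(m+2\sqrt Q)^2\le CD$. ∎

## 5. Proof of Theorem A

By intersecting with large balls and passing to the limit, it suffices to prove (2) for bounded $E$. We keep the normalization of Section 2.

**Lemma 4.** *If $E$ is bounded, $|E|=1$ and $\alpha(E)>\varepsilon_0$, then there is a set $F$ with $|F|=1$, $P(F)\le P(E)$ and $\alpha(F)=\varepsilon_0$.*

This lemma implies (2). If $\alpha(E)\le\varepsilon_0$, we use Proposition 3. Otherwise we apply Proposition 3 to $F$ and use $\alpha(E)\le2$:
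$$P(E)-I_1\ge P(F)-I_1\ge c\,\varepsilon_0^2\ge\tfrac c4\,\varepsilon_0^2\,\alpha(E)^2 .$$

*Proof of Lemma 4 in $\mathbb R^n$ and $\mathbb H^n$.* For a half-space $\Pi$ with reflection $\varsigma$, the polarization of a set $F$ is
$$F^\Pi=\big((F\cup\varsigma F)\cap\Pi\big)\cup(F\cap\varsigma F).$$
Polarization preserves volume, does not increase perimeter and contracts $L^1$ distances [Ba].

Finitely many polarizations bring $E$ arbitrarily close to a ball. We recall the standard argument. Consider all iterated polarizations of $E$ by half-spaces containing $o$. Their $L^1$ closure is compact, since they lie in a fixed ball and have bounded perimeter. It is also invariant under these polarizations. A minimizer of $\int_Fd(o,x)\,dx$ in the closure is fixed by every polarization with $o\in\operatorname{int}\Pi$, so it is a ball.

For bounded $F$, the map $\Pi\mapsto F^\Pi$ is continuous in $L^1$, and $F^\Pi=F$ when $\Pi\supset F$. The space of half-spaces is path connected. So $F$ is joined to each $F^\Pi$ by a continuous path of sets of the same volume and no larger perimeter. Concatenating such paths joins $E$ to a set with $\alpha<\varepsilon_0$. Since $\alpha$ is continuous, it takes the value $\varepsilon_0$ on the way.

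*Proof of Lemma 4 in $\mathbb S^n$.* By compactness, some set $F$ minimizes perimeter subject to $|F|=1$ and $\alpha(F)\ge\varepsilon_0$. Suppose that $\alpha(F)>\varepsilon_0$. Then $F$ is an $L^1$-local minimizer of perimeter at fixed volume. We show that $F$ is a ball, which is a contradiction. The argument is that of Barbosa, do Carmo and Eschenburg [BCE].

Work on the unit sphere in $\mathbb R^{n+1}$ and put $d=n-1$. We use the following standard facts [Mo, MR].

* $S=\partial^*F$ is a smooth hypersurface with constant mean curvature $h=\operatorname{tr}A$, where $A$ is its second fundamental form. The set $\overline S\setminus S$ has dimension at most $n-8$.
* There are $\varphi_k\in C_c^\infty(S;[0,1])$ with $\varphi_k\to1$ a.e. and $\int_S|\nabla\varphi_k|^2\to0$.
* With $\mathcal L=\Delta_S+|A|^2+d$, we have $\int_Sf\mathcal Lf\le0$ for all $f\in C_c^\infty(S)$ of mean zero.

Let $u$ be smooth and bounded on $S$, with mean zero. Fix $\psi\in C_c^\infty(S)$ with $\int\psi=1$, and test with $f=\varphi_ku-(\int\varphi_ku)\psi$. We have $\int\varphi_ku\to0$ and
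$$\int\varphi_ku\,\mathcal L(\varphi_ku)=\int\big(\varphi_k^2\,u\mathcal Lu-u^2|\nabla\varphi_k|^2\big).$$
It follows that
$$\limsup_k\int_S\varphi_k^2\,u\mathcal Lu\le0 .\tag{19}$$
A nonzero locally constant $u$ would violate (19), so $S$ is connected.

The position vector $x$ and the normal $\nu$ satisfy
$$\Delta_Sx=-d\,x-h\nu,\qquad \Delta_S\nu=-hx-|A|^2\nu.$$
The vector $u=d\,x+h\nu=-\Delta_Sx$ is bounded. It has mean zero, because $\int\varphi_ku=\int\nabla\varphi_k\cdot\nabla x\to0$. Direct computation gives
$$\mathcal Lu=(d|A|^2-h^2)\,x,\qquad u\cdot\mathcal Lu=d\,(d|A|^2-h^2)\ge0 .$$
Summing (19) over the components of $u$ and using Fatou's lemma, we get $d|A|^2=h^2$. So $S$ is connected and umbilic with constant curvature. It therefore lies in a geodesic sphere, and $F$ is a ball. ∎

**Sharpness.** Let $f(\theta)=\theta_1\theta_2$ and $E_\varepsilon=\{t<1+\varepsilon f(\theta)\}$, so that $|E_\varepsilon|=1$. The function $f$ has eigenvalue $2n/(n-1)$ on $\Sigma$, and
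$$\|f\|_2^2=\frac1{n(n+2)},\qquad\|f\|_1=\frac2{\pi n}.$$
By (3),
$$P(E_\varepsilon)-I_1=\frac{\varepsilon^2}2\int_\Sigma(|\nabla f|^2-f^2)\,d\sigma+o(\varepsilon^2).$$

An optimal ball for $E_\varepsilon$ has its center within $O(\varepsilon)$ of $o$. So it has the form $\{t<1+l(\theta)+O(\varepsilon^2)\}$ with $l$ linear. Since $f$ is even and $l$ is odd, $\|\varepsilon f-l\|_1\ge\varepsilon\|f\|_1$. Thus $\alpha(E_\varepsilon)=\varepsilon\|f\|_1+O(\varepsilon^2)$, and
$$\lim_{\varepsilon\to0}\frac{P(E_\varepsilon)-I_1}{\alpha(E_\varepsilon)^2}=\frac{\pi^2}8\,\frac{n(n+1)}{(n-1)(n+2)}\le\frac{3\pi^2}{16}<2 .$$
This completes the proof of Theorem A, and of Theorem B(i). ∎

## 6. Proofs of Theorems B(ii), B(iii) and C

In $\mathbb R^n$, dilate so that $B$ has radius $1$. Our normalization then reads
$$t=|x|^n,\qquad I_1=\frac{n^2}{n-1}\le2n,\qquad H=n,\qquad D=I_1\,\delta(E).$$
If $\alpha(E)>\varepsilon_0$, then $D\ge c$ by Theorem A. In that case (ii) and (iii) follow from $\mathcal X(E)\le P(E)=D+I_1$, $\mathcal A_0\le2$ and $\kappa\ge1$. So assume $\alpha(E)\le\varepsilon_0$, and take the center given by Proposition 3 as the origin.

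**Proof of (ii).** The integral in (ii) with $y=0$ equals $2\mathcal X(E)$. By (11),
$$\mathcal X(E)\le D+2Q+nm_++I(m_-).$$
By (12) and (13), $D_-\le CD$. By (15) and (16), $I(m_-)\le D_-+2I_1q\le CnD$. Hence $\mathcal X(E)\le CnD$.

For sharpness take two equal balls whose distance tends to infinity. By (4), $\mathcal X(E)\ge I(\frac12)-o(1)\ge I_1/2-o(1)$ for every center. On the other hand, $D=(2^{1/n}-1)I_1\le I_1/n$. ∎

**Proof of (iii).** Choose a unit vector $e$ such that
$$|\bar x|=\bar x\cdot e=\int(\chi_E-\chi_B)\,x\cdot e.$$
We apply Cauchy–Schwarz separately in the two tails and in the shell. Using $\mathrm{Cov}\,B=\frac1{n+2}\mathrm{Id}$, $\int(\theta\cdot e)^2d\sigma=\frac1n$ and (18), we obtain
$$|\bar x|\le m_+|\bar x|+\sqrt{\kappa m_+/n}+\sqrt{m_-/n}+4\sqrt{Q/n}.$$
By Proposition 3, $|\bar x|\le C\sqrt{\kappa D/n}$. If $\omega_n$ is the Lebesgue volume of the unit ball, then
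$$\frac{|B\Delta(B+\bar x)|}{|B|}\le\frac{2\omega_{n-1}}{\omega_n}|\bar x|\le C\sqrt n\,|\bar x| .$$
Therefore $\mathcal A_0(E)\le|E\Delta B|+C\sqrt{\kappa D}\le C\sqrt{\kappa D}$.

Now let $E$ be convex. Each slab $\{|x\cdot e|\le3/\sqrt n\}$ contains at least $\frac89$ of $B$, hence at least $\frac34$ of $E$. Borell's lemma [Bo] states that if a symmetric convex set $T$ has mass at least $\frac34$ for a log-concave probability measure, then the complement of $sT$ has mass at most $3^{-s/2}$ for $s\ge1$. Hence $\int_E(x\cdot e)^2\le C/n$ for every unit vector $e$, and $\kappa\le C$.

Sharpness follows from the sets $E_\varepsilon$ of Section 5, which are convex for small $\varepsilon$. ∎

**Proof of Theorem C.** By approximation, assume that $E$ is smooth and bounded. By scaling, (2) holds on the sphere of radius $\sqrt N$ in $\mathbb R^{N+1}$ with its probability measure. Apply it to the set $E_N$ of points whose first $n$ coordinates lie in $E$, and let $v_N$ be the measure of $E_N$.

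The density of any fixed number of coordinates converges, locally uniformly and in $L^1$, to the Gaussian density. Projection is $1$-Lipschitz. So $v_N\to\gamma(E)$ and $\limsup P(E_N)\le P_\gamma(E)$. The caps of measure $v_N$ are the sets $\{x\cdot\omega<s_N\}$, where $s_N\to s$, and
$$I(v_N)\to\varphi(s),\qquad I(v_N)\,|I''(v_N)|=\frac{N-1}{N-s_N^2}\to1 .$$

After rotating the last $N+1-n$ coordinates, we may take the direction of an optimal cap in $\mathbb R^{n+1}$. Along a subsequence it converges to $\omega_+=(e\cos\vartheta,\sin\vartheta)$, with $e\in S^{n-1}$ and $0\le\vartheta\le\pi/2$. Let $\beta$ be the Gaussian measure of $(E\times\mathbb R)\Delta\{x\cdot\omega_+<s\}$. Passing to the limit in (2) gives
$$c_0\beta^2\le\varphi(s)\big(P_\gamma(E)-\varphi(s)\big).$$

By symmetry, $\omega_-=(e\cos\vartheta,-\sin\vartheta)$ gives the same $\beta$. So the half-spaces with normals $\omega_\pm$ differ by measure at most $2\beta$. The Gaussian measure of the symmetric difference of two such half-spaces increases with the angle between their normals. Hence those with normals $\omega_+$ and $(e,0)$ also differ by at most $2\beta$. Thus $\alpha_\gamma(E)\le3\beta$. ∎

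For the sets $\{x_3<s+\varepsilon x_1x_2\}$, an expansion as in Section 5 gives deficit $\sim\varphi(s)\varepsilon^2/2$ and asymmetry $\sim2\varphi(s)\varepsilon/\pi$. So the factor $\varphi(s)$ is optimal.

## 7. Proof of Theorem B(iv)

The usual reduction to torsional rigidity through the Kohler-Jobin inequality loses a factor $n$. We therefore work with the eigenfunction itself.

By approximating from inside and joining components with thin tubes, we may assume that $\Omega$ is smooth, bounded and connected. Dilate so that $B$ is the unit ball. In this section we divide both volume and surface measure by $\omega_n$, so $|\Omega|=1$ and $I(v)=nv^{1-1/n}$.

Put $\mu=\lambda_1(\Omega)$ and $\tau=\mu/\lambda_1(B)-1$. We may assume $\tau\le1/(2n)$, since otherwise the claim is trivial. Cheeger's inequality and the test function $1-|x|^2$ give $n^2/4\le\lambda_1(B)\le n(n+4)/2$. Hence
$$n^2/4\le\mu\le2n^2 .$$

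Let $u>0$ be the first eigenfunction, with $\int u^2=1$. It is analytic, so its critical set is null. Let $f$ be its decreasing rearrangement on $(0,1)$, which is bounded and locally absolutely continuous. Put $\Omega_v=\{u>f(v)\}$, so that $|\Omega_v|=v$. Define $U$, $\beta$ and $w$ by
$$U(v)=\int_0^vf,\qquad -f'=\beta\,\frac{\mu U}{I^2},\qquad w=\frac{\mu U^2}{I^2}.$$

**Step 1: level sets.** For a.e. $v$, the boundary $\partial\Omega_v$ is smooth and has normal velocity $\omega=-f'(v)/|\nabla u|$. The coarea formula and the identity $\int_{\partial\Omega_v}|\nabla u|=\mu U$ give
$$\int_{\partial\Omega_v}\omega=1,\qquad\int_{\partial\Omega_v}\frac1\omega=\frac{I^2}\beta .$$
By Cauchy–Schwarz, $I^2\le P(\Omega_v)^2\le I^2/\beta$. So $\beta\le1$ and $\delta(\Omega_v)\le\beta^{-1/2}-1$. Theorem B(i) yields
$$\mathcal A(\Omega_v)^2\le Cn\,(1-\beta(v)),\tag{20}$$
the case $\beta\le\frac12$ being trivial. Cauchy–Schwarz also gives
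$$\Big(\int_{\partial\Omega_v}\Big|\omega-\frac1I\Big|\Big)^2\le\int_{\partial\Omega_v}\frac{(\omega-1/I)^2}\omega=1-\frac{2P(\Omega_v)}I+\frac1\beta\le\frac1\beta-1 .\tag{21}$$

**Step 2: propagation.** Let $B_v$ be concentric open balls of volume $v$, with any center. Put
$$h(v)=|\Omega_v\setminus B_v|=|\Omega_v\cup B_v|-v.$$
This function is $1$-Lipschitz. Divide the points according to which of the two families reaches them first, assigning ties to the balls. The coarea formula gives, for a.e. $v$,
$$h'+1=\int_{\partial\Omega_v\setminus\overline{B_v}}\omega+\int_{\partial B_v\setminus\Omega_v}\frac1I .$$
The two surfaces here have total measure at most $P(\Omega_v)+I(v)-P(\Omega_v\cap B_v)$. Also
$$P(\Omega_v\cap B_v)\ge I(v-h)\ge(1-h/v)I(v).$$
With (21), we obtain
$$h'\le h/v+\delta(\Omega_v)+\sqrt{1/\beta-1}.$$
Hence $(h/v)'\le C\sqrt{1-\beta}/v$, where we use $h'\le1$ when $\beta\le\frac12$. Choose the center optimally for a given $\Omega_{v_1}$ and integrate:
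$$\mathcal A(\Omega)\le\mathcal A(\Omega_{v_1})+C\int_{v_1}^1\sqrt{1-\beta}\,\frac{dv}v .\tag{22}$$

**Step 3: the deficit.** We have $\int_0^1\beta w=-\int_0^1f'U=\int_0^1f^2=1$. Regard $f$ as a radial function on $B$. The solution of $-\Delta F=f$ with zero boundary values satisfies $dF/dv=-U/I^2$. So
$$\int_0^1\frac{U^2}{I^2}=\int_BfF\le\frac1{\lambda_1(B)}.$$
Therefore
$$1\le\int_0^1w\le1+\tau,\qquad\int_0^1(1-\beta)w\le\tau .\tag{23}$$

Choose $v_0$ with $\int_0^{v_0}w=\frac12$. By (23), $1-\beta(v_1)\le2\tau$ for a set of $v_1\in(v_0,1)$ of positive measure. By (20) and (22),
$$\mathcal A(\Omega)\le C\sqrt{n\tau}+CY,\qquad Y:=\int_{v_0}^1\sqrt{1-\beta}\,\frac{dv}v .\tag{24}$$

**Step 4: the bound on $Y$.** Let $Z=vw+vf^2-fU$. Then $Z(0+)=0$, and differentiation gives
$$Z'=\frac2nw-(1-\beta)w+2(1-\beta)\frac{\mu vfU}{I^2}.$$
By (23), $Z\ge\frac1n-\tau\ge\frac1{2n}$ on $[v_0,1]$. We use this twice.

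First, $vf\le U$, so $vw\ge Z\ge\frac1{2n}$ on $[v_0,1]$. Hence $\log(1/v_0)\le2n\int_{v_0}^1w\le2n$. On that interval it follows that
$$\frac1{v^2w}=\frac{n^2v^{-2/n}}{\mu U^2}\le\frac{4e^4}{U^2}.$$

Second, on the same interval,
$$\frac1{2nU^2}\le\frac Z{U^2}=-\Big(\frac{vf}U\Big)'+(1-\beta)\frac{\mu v}{I^2}\le-\Big(\frac{vf}U\Big)'+\frac{2(1-\beta)}v .$$
Since $0\le vf/U\le1$, integration gives $\int_{v_0}^1U^{-2}\le2n(1+2Y)$.

By Cauchy–Schwarz and (23),
$$Y^2\le\tau\int_{v_0}^1\frac{dv}{v^2w}\le Cn\tau\,(1+Y).$$
As $n\tau\le\frac12$, this gives $Y\le C\sqrt{n\tau}$. Now (24) proves (iv).

Two distant equal balls have $\mathcal A=1$ and $\tau=2^{2/n}-1\le2/n$, which proves sharpness. ∎
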